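# Global Arnold Diffusion in Polynomial Time and Stochastic Behavior in Typical Nearly Integrable Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hamiltonians $h(p)+\varepsilon P(\theta,p)$ with $n\ge3$ degrees of freedom, where $h$ is strictly convex and $P$ is of class $C^r$, $r\geq 2$. For almost every $P$, in the sense of prevalence, we obtain the following as $\varepsilon\to0$.

(i) For each $\delta>0$, some orbit becomes $\delta$-dense in the whole energy surface within time $\varepsilon^{-\beta}$, where $\beta$ depends only on $n$ and $r$.

(ii) There is symbolic dynamics between any finitely many open sets, with the same transition time.

(iii) Every continuous path on the energy surface of $h$ is a scaling limit of the action variable on this time scale.

(iv) On suitable sets of positive measure, the action converges to any prescribed diffusion process.

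For $C^\infty$ perturbations, $\varepsilon^{-\beta}$ is replaced by any prescribed function that grows faster than all powers of $1/\varepsilon$. In both cases the type of growth is optimal. The proof is variational and uses no invariant cylinders.

## 1. Introduction

### 1.1. Motivation

Arnold [1] found a nearly integrable system whose actions drift by an amount independent of the size of the perturbation. He conjectured that, in the general case, any two regions of an energy surface are joined by an orbit. Chirikov [14] argued that the drift resembles a diffusion process. Both predictions raise the question of time. A drift of unknown duration cannot be compared with stability estimates, and cannot be rescaled to a stochastic limit.

Capiński and Gidea [10] gave a quantitative picture for a model of the three-body problem. They obtained a bound on the diffusion time, symbolic dynamics in the energy, and convergence to Brownian motion on selected sets of positive measure. Their unperturbed system is already chaotic, and the energy moves in an interval of length $10^{-6}$.

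Arnold's general case is the *a priori stable* one, where the unperturbed system is integrable. There, diffusing orbits are known to exist for cusp-generic smooth perturbations of convex systems. The proofs rest on Baire category and compactness, and give no bound on the time. In this paper we establish the quantitative picture for typical a priori stable systems, on the entire energy surface and in every dimension $n\geq 3$.

### 1.2. Brief description of the main results

We add a random potential $V(\theta)$ to an arbitrary perturbation $P$. Almost surely, for all small $\varepsilon$, an orbit can follow any given finite path of simple resonances, cross the double resonances on it, and do so in polynomial time. It can also wait for prescribed times along the way. The four statements in the abstract follow from this.

### 1.3. Methodology

We minimize the action slightly above the critical energy, so that all minimizers have polynomially bounded duration. The minimization problems then form a family that is Lipschitz in finitely many parameters. A union bound controls all of them at once and gives two facts.

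1. For each cohomology class, all long almost minimizing curves pass very near one of $n+2$ points.
2. Away from the recurrent curves, almost minimizers between two such points lie in a few thin tubes.

Near a resonance, closed almost minimizers avoid a slab of the torus, which we call a *wall*. We force a curve through the wall. It must cross inside a tube, and there the cohomology class can be changed by a polynomially small amount in any direction. Walls are produced by an averaging argument that needs only $C^0$ estimates.

### 1.4. Related works

Our variational framework comes from Mather [24], Bessi [8], Cheng and Yan [13] and Bernard [3]. Forcing connections in a double cover appears in [15, 3].

Generic diffusion in a priori stable systems was announced by Mather [25]. A drift of size independent of $\varepsilon$ was proved in all dimensions by Bernard, Kaloshin and Zhang [6]. Global results are due to Kaloshin and Zhang [20], Cheng [11] and Marco [22] in the lowest dimension, and to Cheng and Xue [12] in all dimensions. These results hold for cusp-generic perturbations and contain no time estimate. Cheng and Xue ask for an effective proof that avoids the Aubry–Mather theory of twist maps. We give one, although our exponent worsens with $n$, whereas they hope for faster diffusion in higher dimension.

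Diffusion times are known for a priori unstable systems [7, 26] and for specially built examples such as [27]. Stochastic limits on special sets were obtained in [10] and, for the restricted three-body problem, in [18]. We know of no earlier published upper bound on the diffusion time for typical a priori stable systems.

Several ingredients adapt known ideas:

- Lemma 3 is a quantitative form of the arguments of Mañé [21] and of Bernard and Contreras [5].
- Lemma 10 is related to Bernard's semicontinuity theorem [4].
- Lemma 11 is close to results of Massart [23].
- Our passage through a double resonance follows the geometric picture of Mather, of Kaloshin and Zhang [20], and of Cheng [11].

## 2. Statement of the main theorem

### 2.1. Model

Let $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ with $n\ge3$. Let $h:\mathbb R^n\to\mathbb R$ be smooth, with bounded and uniformly positive definite Hessian. Fix $E>\min h$, and write $\Sigma=\{h=E\}$ and $\omega=\nabla h$. We consider
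$$H(\theta,p)=h(p)+\varepsilon\big(P(\theta,p)+V(\theta)\big),$$
where $P$ and $V$ are of class $C^r$, $r\in\{2,3,\dots,\infty\}$. Only the values of $P$ near $\mathbb T^n\times\Sigma$ matter, so we assume that it has compact support. An *orbit* always means a solution on $\{H=E\}$.

### 2.2. Main theorem

For $r<\infty$ put $T_*(\varepsilon)=\varepsilon^{-\beta}$, with $\beta$ given by the theorem. For $r=\infty$ let $T_*$ be any function such that $\varepsilon^NT_*(\varepsilon)\to\infty$ as $\varepsilon\to0$, for every $N$.

**Theorem 1.** *There are an exponent $\beta=\beta(n,r)$, for $r<\infty$, and a compactly supported probability measure on $C^r(\mathbb T^n)$, such that for every $P$ and almost every $V$ the following hold.*

1. *(Diffusing orbits) For each $\delta>0$ and all sufficiently small $\varepsilon$, there is an orbit segment of duration at most $T_*(\varepsilon)$ that is $\delta$-dense in $\{H=E\}$.*

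2. *(Symbolic dynamics) Let $U_1,\dots,U_J$ be open subsets of the phase space that meet $\mathbb T^n\times\Sigma$. For all sufficiently small $\varepsilon$ and every infinite sequence $(i_j)$ in $\{1,\dots,J\}$, some orbit visits $U_{i_j}$ at a time $t_j$, with $1\le t_{j+1}-t_j\le T_*(\varepsilon)$ for all $j$.*

3. *(Prescribed drift) Let $T(\varepsilon)\ge T_*(\varepsilon)$. For every continuous $f:[0,1]\to\Sigma$ there are orbits $(\theta_\varepsilon,p_\varepsilon)$ with*
$$\lim_{\varepsilon\to0}\ \sup_{t\in[0,1]}|p_\varepsilon(tT(\varepsilon))-f(t)|=0 .$$

4. *(Stochastic behavior) Let $T(\varepsilon)\ge T_*(\varepsilon)$, and let $X_t$, $t\in[0,1]$, be any process on $\Sigma$ with continuous paths, for instance Brownian motion. There are sets $\Omega_\varepsilon\subset\{H=E\}$ of positive Liouville measure such that, under the normalized measure on $\Omega_\varepsilon$, the process $t\mapsto p(tT(\varepsilon))$ converges in distribution to $X_t$ in $C([0,1],\mathbb R^n)$.*

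**Remark 1.** The quantifiers on $P$ and $V$ are those of prevalence [19]. In particular, the conclusions hold for a dense set of perturbations. For $r=\infty$ the measure depends on $T_*$.

**Remark 2.** Bounemoura [9] proved that, for $3\le r<\infty$, all orbits satisfy $|p(t)-p(0)|\le C\varepsilon^{1/2n}$ for $|t|\le C^{-1}\varepsilon^{-(r-2)/2n}$. So for such $r$ the typical diffusion time lies between two powers of $1/\varepsilon$, and for $r=\infty$ no power suffices. We do not determine the best exponent.

**Remark 3.** As in [10], the sets $\Omega_\varepsilon$ are selected and small. For large $r$ they must be small, by the KAM theorem. The theorem does not cover analytic perturbations or specific systems such as the three-body problem.

## 3. Tools

Throughout, $\varepsilon$ is small and $C$ denotes constants independent of $\varepsilon$. Let $\bar\varepsilon$ be the power of $2$ with $\bar\varepsilon/2<\varepsilon\le\bar\varepsilon$. We use the scales
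$$\ell=\bar\varepsilon^{\,2n+5},\qquad d=\bar\varepsilon^{\,\beta_1},\qquad D=d^4,\qquad T_0=D^{-\beta_2},\qquad e=D^{4n+12}/T_0 .$$
The integers $\beta_1\ge2n+5$ and $\beta_2\ge1$ are chosen in Section 6.

### 3.1. The action

The Lagrangian of $H$ is $L=L_0-\varepsilon V$, where $L_0$ does not depend on $V$. It satisfies
$$C^{-1}|v-\omega(c)|^2-C\varepsilon\ \le\ L(\theta,v)-c\cdot v+h(c)\ \le\ C|v-\omega(c)|^2+C\varepsilon. \tag{1}$$
We identify orbits with their projections to $\mathbb T^n$. Let $R$ bound the speed of all solutions of energy at most $E$.

Let $-\alpha(c)$ be the infimum of the mean of $L-c\cdot\dot\gamma$ over closed curves. The function $\alpha$ is convex and $|\alpha-h|\le C\varepsilon$. Put
$$\mathcal C=\{c:\alpha(c)=E-e\}.$$
For $p\in\Sigma$, let $c(p)\in\mathcal C$ lie on the ray from the minimum point of $h$ through $p$. Then $|c(p)-p|\le C\varepsilon$. By convexity, $c(\cdot)$ is $C$-Lipschitz.

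For a curve $\gamma$ of duration $T$, define its displacement and its *action* by
$$\Delta\gamma=\int_0^T\dot\gamma\,dt,\qquad S_c(\gamma)=\int_0^T\big(L(\gamma,\dot\gamma)-c\cdot\dot\gamma+E\big)\,dt .$$
By the weak KAM theorem [16], for each $c$ with $\alpha(c)\le E$ there is a $C$-Lipschitz function $u$ on $\mathbb T^n$ such that
$$S_c(\gamma)-u(\gamma(T))+u(\gamma(0))\ \ge\ (E-\alpha(c))\,T . \tag{2}$$
For every $T$, equality holds along some curve of speed at most $R$. We call the left side of (2) the *excess*. It is additive and nonnegative. Hence, for $c\in\mathcal C$, a curve of action at most $C$ has duration and length at most $C/e$, and its subarcs also have bounded action.

For a primitive $k\in\mathbb Z^n$, let $\mathbb T_k=\mathbb R^n/\{j\in\mathbb Z^n:k\cdot j\text{ even}\}$. There are finitely many such double covers. On $\mathbb T^n$ or $\mathbb T_k$, let $m_c(x,y)$ be the infimum of $S_c$ over curves of any duration from $x$ to $y$. For $c\in\mathcal C$ and $x\ne y$ it is attained by an orbit, by Tonelli's theorem. A curve from $x$ to $y$ is *$\delta$-minimal* if its action is at most $m_c(x,y)+\delta$. Its subarcs are then $\delta$-minimal too.

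**Lemma 1.** *Let $c\in\mathcal C$. Then $m_c(x,y)\le C\min(\operatorname{dist}(x,y),\sqrt\varepsilon)$. A $\sqrt\varepsilon$-minimal orbit of duration at least $\varepsilon^{-1/2}$ satisfies $|p-c|+|\dot\gamma-\omega(c)|\le C\sqrt\varepsilon$ at all times.*

**Proof.** For the first claim use a segment of unit speed, or a segment of duration $\varepsilon^{-1/2}$ and velocity $\omega(c)+O(\sqrt\varepsilon)$. For the second, (1) shows that $|\dot\gamma-\omega(c)|^2$ has mean at most $C\varepsilon$ on each subarc of duration $\varepsilon^{-1/2}$. The claim follows since $\dot\gamma=\omega(p)+O(\varepsilon)$ and $|\dot p|\le C\varepsilon$. ∎

### 3.2. Walls, clocks and jumps

The following definitions involve a small constant $\kappa>0$, independent of $\varepsilon$. From now on $C$ may depend on $\kappa$.

**Definition 1.** A *wall* of type $k$ for $c\in\mathcal C$ is a smooth map $\psi:\mathbb T^n\to\mathbb R/\mathbb Z$, homotopic to $\theta\mapsto k\cdot\theta$ with $k$ primitive, such that:

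- $|d\psi|\le1/\kappa$ and $|d\psi\cdot\omega(c)|\le\sqrt\varepsilon/\kappa$;
- every closed curve of duration $T\ge1$ that meets $W=\{|\psi|\le1/4\}$ has action at least $\kappa\min(\varepsilon T,\sqrt\varepsilon)$.

**Definition 2.** Let $c$ have a wall of type $k$. A *clock* for $c$ is a primitive $\tau\in\mathbb Z^n$ with $|\tau|\le1/\kappa$, together with an arc $I\subset\mathbb R/\mathbb Z$ of length at least $\kappa$, such that:

- **(K1)** $\alpha(c-\kappa\sqrt\varepsilon\,\tau)\le E-\kappa^2\varepsilon$.
- **(K2)** If two orbits of duration $1/\varepsilon$ are joined at a point with $\tau\cdot\theta\in I$, and form a $d$-minimal curve in $\mathbb T_k$, then $\tau\cdot\dot\gamma$ has the same strict sign on both sides of the junction.

Applying (2) to $c-\kappa\sqrt\varepsilon\,\tau$, we see that every curve of duration $T$ and action at most $C$ satisfies
$$\tau\cdot\Delta\gamma\ge\varepsilon T-1/\varepsilon. \tag{3}$$
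If $\kappa$ is small, some $\tau$ among the coordinate vectors and their negatives has $\tau\cdot\omega(c)\ge2\kappa$. By Lemma 1 it is a clock, with $I=\mathbb R/\mathbb Z$, for $c$ and for nearby classes. We call it a *fast clock*.

**Definition 3.** Let $c,c'\in\mathcal C$ have walls and a common clock $\tau$, with $|c-c'|\le\sqrt\varepsilon/\kappa$. The pair $(c,c')$ is a *jump* if there is a compact subset $J$ of a level $\{\tau\cdot\theta=s\}$ with two properties. First, near $J$ the form $(c-c')\cdot d\theta$ has a primitive $\chi$ with $|\chi|\le1$. Second:

- **(J)** Let $\gamma^-,\gamma^+$ be orbits of duration $1/\varepsilon$, joined at $x\in J$, and $d$-minimal for $c$ and $c'$ in the respective covers. Suppose they minimize $S_c(\gamma^-)+\chi(x)+S_{c'}(\gamma^+)$, up to $d$, among pairs of curves in $\mathbb T^n$ with the same outer endpoints that are joined at a point of $J$. Then $x$ is in the relative interior of $J$, and $\tau\cdot\dot\gamma$ has the same strict sign on both sides.

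### 3.3. The random potential

For each $j\ge1$ fix a smooth partition of unity $(V_{j,i})_i$ on $\mathbb T^n$. We require at most $C2^{nj}$ members, supports of diameter at most $2^{-j}$ with bounded overlap, and $\|V_{j,i}\|_{C^s}\le C_s2^{sj}$ for all $s$. We call these functions *bumps of scale* $2^{-j}$. Put
$$V=\sum_{j,i}a_j\,\xi_{j,i}\,V_{j,i},$$
where the $\xi_{j,i}$ are independent and uniform on $[-1,1]$. For $r<\infty$ take $a_j=2^{-(r+1)j}$. For $r=\infty$ the $a_j$ are chosen in Section 6. The law of $V$ has compact support in $C^r$.

**Definition 4.** Measures $\mu_0,\dots,\mu_m$ on $\mathbb T^n$ form a *staircase* of size $m$ and scale $\lambda$ if there are bumps $V_1,\dots,V_m$ of scale $\lambda$ with
$$\mu_i(V_j)=0\ \text{ for } i<j,\qquad \mu_j(V_j)\ge\lambda^{n+1},\qquad \mu_i(V_j)\le1/\lambda\ \text{ for all } i,j.$$

The *occupation measure* of a curve is $f\mapsto\int f(\gamma(t))\,dt$.

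## 4. Master theorems

### 4.1. Master theorem for nondegeneracy

**Condition C1.** For every $c\in\mathcal C$:

- **(C1.i)** There are at most $n+2$ points of $\mathbb T^n$, called *anchors*, such that every curve of duration $T_0$, speed at most $R$ and action at most $1/D$ passes within distance $D$ of an anchor.
- **(C1.ii)** For every $k$ and all $a,b\in\mathbb T_k$, consider the $d$-minimal curves from $a$ to $b$ of speed at most $R$ and duration at most $e^{-2}$. Their occupation measures contain no staircase of scale $\ell$ and size $\lfloor1/\varepsilon\rfloor$.

**Theorem 2.** *One can choose $\beta,\beta_1,\beta_2$ and $(a_j)$, independently of $P$, so that $e^{-4}\le T_*(\varepsilon)$ and, almost surely, C1 holds for all small $\varepsilon$. For $r<\infty$ the exponents depend only on $n$ and $r$. For $r=\infty$, $\beta_1$ and $\beta_2$ depend on $\bar\varepsilon$.*

The proof is in Section 6.

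### 4.2. Master theorem for diffusion

**Condition C2.** The classes $c_0,\dots,c_N\in\mathcal C$ satisfy:

- **(C2.i)** Each $c_i$ has a wall.
- **(C2.ii)** For each $i<N$, either $|c_{i+1}-c_i|\le e^2$ or $(c_i,c_{i+1})$ is a jump.

**Theorem 3.** *Fix $\kappa$, let $\varepsilon$ be small, and assume C1 and C2. For any $w_0,\dots,w_N\ge1/\varepsilon$ there are an orbit and times $s_0<t_0<s_1<\dots<s_N<t_N=s_{N+1}$ with*
$$t_i-s_i=(1+O(\sqrt\varepsilon))\,w_i,\qquad s_{i+1}-t_i\le C/e,\qquad |p(t)-c_i|\le C\sqrt\varepsilon\ \text{ on }[s_i,s_{i+1}].$$
*Neither the constants nor the bound on $\varepsilon$ depend on $N$.*

The proof is in Section 7.

### 4.3. Master theorem for resonant paths

The *rank* of $p\in\Sigma$ is the rank of the lattice $\{k\in\mathbb Z^n:k\cdot\omega(p)=0\}$. The map $p\mapsto\omega(p)/|\omega(p)|$ identifies $\Sigma$ with the unit sphere. A *segment* is an arc of a great circle that joins a point of rank one, with lattice $\mathbb Zk$, to a point of rank two in $k^\perp$, and contains no point of rank three or more. An *admissible path* is a finite concatenation of segments, run in either direction, that begins and ends at points of rank one.

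**Theorem 4.** *Fix an admissible path from $p$ to $p'$. Almost surely there is $\kappa>0$ such that, for all small $\varepsilon$, C2 holds for a sequence with $c_0=c(p)$, $c_N=c(p')$ and $N\le C/e^2$, all of whose terms lie within $C\sqrt\varepsilon$ of the path.*

The proof is in Section 8.

## 5. Proof of the main theorem

**Lemma 2.** *Let $B$ be an open ball in the sphere, smaller than a hemisphere. Any two points $a,a'\in B$ of rank one are joined by an admissible path in $B$.*

**Proof.** Let $\mathbb Zk$ and $\mathbb Zk'$ be their lattices. Choose a primitive $k''\ne\pm k,\pm k'$ whose hyperplane meets both $k^\perp\cap B$ and $k'^\perp\cap B$. It suffices to approximate a hyperplane through $a$ and $a'$ if $k\ne\pm k'$, and one through $a$ otherwise. Pick $a''\in k''^\perp\cap B$ of rank one. Join $a,b,a'',b',a'$ in this order, where $b\in k^\perp\cap k''^\perp\cap B$ and $b'\in k'^\perp\cap k''^\perp\cap B$ are generic.

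Suppose the arc from $a$ to $b$ contains a point of rank at least three. Then there are integer vectors $k_1,k_2$, independent modulo $k$, such that the surjection $\Phi=(k_1,k_2):k^\perp\to\mathbb R^2$ sends $a$ and $b$ to dependent vectors. Since $\Phi a\neq0$, this confines $b$ to the hyperplane $\Phi^{-1}(\mathbb R\Phi a)$ of $k^\perp$. That hyperplane contains $a$, so it differs from $k^\perp\cap k''^\perp$. A generic $b$ avoids these countably many hyperplanes. The other three arcs are treated in the same way. ∎

**Proof of Theorem 1.** Fix a countable set of points of rank one such that every open subset of $\Sigma$ contains some of them with $|k|$ arbitrarily large. For each pair of these points, and each ball of a countable base that contains both, fix a path as in Lemma 2. Almost every $V$ satisfies Theorem 2, and satisfies Theorem 4 for all these paths.

*Part 2.* Choose closed balls inside the $U_i$, centered on $\mathbb T^n\times\Sigma$. Near the action of each center choose a point $p_i$ of our set with $|k_i|$ large. The linear flow of frequency $\omega(p_i)$ is minimal on each torus $k_i\cdot\theta=\text{const}$, and these tori are $1/|k_i|$-dense. So every orbit that keeps $|p-p_i|\le C\sqrt\varepsilon$ enters the $i$-th ball within a bounded time.

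Join the $p_i$ by finitely many of our paths. Given a finite word, concatenate the corresponding sequences from Theorem 4, and apply Theorem 3 with all waiting times equal to $1/\varepsilon$. Each transition takes time at most $C/e^3\le T_*$. The bounds do not depend on the word, so infinite words follow by compactness.

*Part 1.* Apply the same construction to a finite cover of $\mathbb T^n\times\Sigma$ by small balls. The total time is at most $C/e^3$.

*Part 3.* Fix $\delta>0$ and divide $[0,1]$ into short intervals $I_j$. Choose points $p_j$ of our set near $f(I_j)$, and join consecutive points by paths that stay within $\delta$ of $f(I_j)$. Apply Theorem 3, waiting for time $|I_j|\,T(\varepsilon)$ at $c(p_j)$ and for time $1/\varepsilon$ at the other classes. Add one more long wait at the end. The total timing error is $O(\sqrt\varepsilon\,T(\varepsilon)+e^{-3})=o(T(\varepsilon))$. So the rescaled action stays within $C\delta$ of $f$ for small $\varepsilon$. Now let $\delta\to0$ slowly with $\varepsilon$.

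*Part 4.* Approximate the law of $X$ weakly by a finite combination $\sum q_j\delta_{f_j}$. By Part 3 and continuous dependence on initial data, for small $\varepsilon$ each $f_j$ is followed, up to a given error, by all orbits from a nonempty open subset of $\{H=E\}$. Inside these open sets choose disjoint sets whose measures are proportional to $q_j$, and let $\Omega_\varepsilon$ be their union. A diagonal argument finishes the proof. ∎

## 6. Nondegeneracy

**Lemma 3.** *Let $\mathcal F$ be a family of pairs $(s,\mu)$, independent of $V$, where $s\in\mathbb R$ and $\mu$ is a measure on $\mathbb T^n$ of uniformly bounded mass. Give such a pair the value $s-\varepsilon\mu(V)$. Let $\lambda=2^{-j}$. The probability that the pairs whose value is less than $\delta$ above the infimum contain a staircase of size $m$ and scale $\lambda$ is at most*
$$\lambda^{-C(m,n)}\big(\delta/(\varepsilon a_j)\big)^m .$$

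**Proof.** The event is open, hence measurable. There are at most $\lambda^{-C}$ choices of the bumps $V_1,\dots,V_m$. Fix one choice, and fix all coefficients of $V$ except the vector $\xi\in[-1,1]^m$ belonging to these bumps.

A staircase gives vectors $g_i=(\mu_i(V_l))_{1\le l\le m}$ with $g_0=0$. The matrix $G$ with rows $g_1,\dots,g_m$ is triangular, and its inverse has norm at most $\lambda^{-C}$. Divide the possible matrices into $\lambda^{-C''}$ cells of diameter $\lambda^{C'}$, with $C'$ large compared with $C$.

Suppose $\xi$ and $\xi'$ admit staircases whose matrices lie in the same cell. Compare the $i$-th pair for $\xi$ with the $l$-th pair for $\xi'$, first at $\xi$ and then at $\xi'$. Adding the two inequalities gives
$$\varepsilon a_j\,(g_i-g'_l)\cdot(\xi'-\xi)\le2\delta .$$
Use this for the index pairs $(i,0)$ and $(0,i)$. We obtain
$$|g_i\cdot(\xi'-\xi)|\le\frac{2\delta}{\varepsilon a_j}+\lambda^{C'}|\xi'-\xi|\qquad(1\le i\le m).$$
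Inverting $G$ and absorbing the last term gives $|\xi'-\xi|\le\lambda^{-C}\delta/(\varepsilon a_j)$. Sum over the cells and the bumps. ∎

**Proof of Theorem 2.** First let $r<\infty$. Fix $\bar\varepsilon$ so small that the constants depending on $h$ and $P$ are below $1/\bar\varepsilon$. We bound the probability that C1 fails for some $\varepsilon\in(\bar\varepsilon/2,\bar\varepsilon]$.

*(C1.i).* Call a curve as in (C1.i) *good*. Its normalized occupation measure gives mass at least $D^{n+1}$ to some bump of scale $D$. Choose a good curve and such a bump. Then choose a good curve that misses the supports of the bumps chosen so far, together with such a bump for it, and continue. If this stops after at most $n+2$ curves, one point from each support gives the anchors. Otherwise, the first $n+3$ curves, in reverse order, form a staircase of size $n+2$.

By (2), good curves minimize the mean of $L-c\cdot\dot\gamma$ up to $C/(DT_0)$, among all curves of duration $T_0$ and speed at most $R$. This remains true if $(\varepsilon,c)$ is replaced by the nearest point of a grid of mesh $1/T_0$. By Lemma 3 the probability of failure is at most
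$$CT_0^{\,n+1}\,D^{-C}\Big(\frac{C}{DT_0\,\varepsilon D^{r+1}}\Big)^{n+2}\le\frac{D^{-C(n,r)}}{T_0}.$$
Choose $\beta_2=\beta_2(n,r)$ so that this is at most $D$. Now $e$ is a power of $d$ that depends only on $n$ and $r$.

*(C1.ii).* Replace $(\varepsilon,c,a,b)$ by the nearest point of a grid of mesh $e^3$. For each grid point take the family of curves of speed at most $R$ and duration at most $e^{-2}$, with endpoints within $Ce^3$ of the grid endpoints. The curves in (C1.ii) belong to this family and minimize the action in it up to $Cd$.

The number of grid points and covers is at most $d^{1-m}$, for some $m=m(n,r)$ that does not depend on $\beta_1$. By Lemma 3, a staircase of size $m$ occurs with probability at most
$$d^{1-m}\,\ell^{-C(m,n)}\Big(\frac{Cd}{\varepsilon\ell^{r+1}}\Big)^m\le\bar\varepsilon^{\,-C(n,r)}\,d .$$
Choose $\beta_1=\beta_1(n,r)$ so that this is at most $\bar\varepsilon$. If $m\le1/\bar\varepsilon$, a staircase of size $\lfloor1/\varepsilon\rfloor$ contains one of size $m$.

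The Borel–Cantelli lemma now gives C1 for all small $\varepsilon$. Finally, choose $\beta$ with $e^{-4}\le\varepsilon^{-\beta}$.

Now let $r=\infty$. The estimates above used only that $m(n,r)\le1/\bar\varepsilon$, and that $a_j\ge2^{-(r+1)j}$ whenever $2^{-j}\ge D$. Choose integers $r(\bar\varepsilon)\geq 2$ that tend to infinity so slowly that $m\le1/\bar\varepsilon$ and $e^{-4}\le T_*(\varepsilon)$, with all exponents computed for $r(\bar\varepsilon)$. Put
$$r_j=\min\{r(\bar\varepsilon):D(\bar\varepsilon)\le2^{-j}\},\qquad a_j=2^{-(r_j+1)j}.$$
Then $r_j\to\infty$, so $V$ is smooth, and the same estimates apply. ∎

## 7. Existence of diffusing orbits

We prove Theorem 3. In Sections 7.1–7.3 we fix $c\in\mathcal C$ with a wall $\psi$ of type $k$. We also fix $c'\in\mathcal C$ with $|c'-c|\le e^2$. On curves of bounded action, $S_c$ and $S_{c'}$ differ by at most $Ce\le d^2$.

### 7.1. Loops and blocks

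**Lemma 4.** *There are $M\in[D^{-3},1/e]$ and a nonempty set $\mathcal P$ of anchors with the following properties.*

*(a) Through each $a\in\mathcal P$ passes a closed curve $\sigma_a$ of duration at least $M/D$ and action at most $d^2$.*

*(b) Every curve of speed at most $R$, action at most $C$ and duration at least $d^2M$ passes within $D$ of $\mathcal P$.*

**Proof.** Let $T_j=T_0D^{-4j}$, so that $T_{n+3}=1/e$. Let $\mathcal P_j$ be the set of anchors that lie on a closed curve of duration at least $T_j$ and action at most $d^2$. These sets decrease, so $\mathcal P_j=\mathcal P_{j+1}$ for some $j\le n+2$. Put $\mathcal P=\mathcal P_j$ and $M=T_jD^{-3}$. Then (a) holds.

Cut a curve as in (b) into $1/D$ arcs of equal duration. One of them has excess at most $CD$. It lasts at least $T_jD^{-3/2}$, so it contains $n+3$ subarcs of duration $T_0$ separated by gaps $T_j$. By (C1.i), two of these pass within $D$ of the same anchor $a$. Closing up the arc between these two passages gives a closed curve through $a$, of duration at least $T_j$ and action at most $CD\le d^2$. So $a\in\mathcal P$.

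Curves as in (b) exist by the equality case of (2). Hence $\mathcal P$ is nonempty. ∎

We work in $\mathbb T_k$, where $\psi$ lifts to $\tilde\psi:\mathbb T_k\to\mathbb R/2\mathbb Z$. The complement of $W$ lifts to two *sheets*, $O^0=\{1/4<\tilde\psi<3/4\}$ and $O^1=\{5/4<\tilde\psi<7/4\}$. The loops $\sigma_a$ avoid $W$, because $d^2<\kappa\varepsilon$. So each of them has one closed lift in each sheet. From now on $\mathcal P$ denotes the set of all lifts.

A *block* with clock $\tau$ is a curve with $\tau\cdot\Delta\gamma\ge M_*$, for a given threshold $M_*\in[M,M+1]$. By (3), $\tau\cdot\Delta\sigma_a\ge3M$, while every curve of bounded action has $\tau\cdot\Delta\gamma\ge-1/\varepsilon$. Therefore a concatenation of a few curves of bounded action is a block as soon as it includes a full loop $\sigma_a$.

**Lemma 5.** *Let $\gamma$ minimize $S_c$ or $S_{c'}$ among blocks with given endpoints. Then $\gamma$ is an orbit of action at most $C$, and each third of it passes within $D$ of $\mathcal P$. Its subarcs of duration $1/\varepsilon$ are $Cd^2$-minimal, and $|p-c|\le C\sqrt\varepsilon$ along $\gamma$.*

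**Proof.** The curve minimizes, with free time, among curves with the same endpoints and displacement. So it is an orbit. Going to some $a\in\mathcal P$, around $\sigma_a$, and on to the endpoint gives a block of bounded action. The duration of $\gamma$ is at least $\kappa M/R$, so Lemma 4(b) applies to each third.

Given a subarc of duration $1/\varepsilon$, replace it by a minimizer. Then insert a loop $\sigma_a$ in a third that is disjoint from it, at a cost of at most $Cd^2$. The result is again a block, so the subarc is $Cd^2$-minimal. The last claim follows from Lemma 1. ∎

### 7.2. Passages through the wall

Define
$$\mathcal N=\{x\in\mathbb T_k:\ m_c(a,x)+m_c(x,b)\le m_c(a,b)+d\ \text{ for some }a,b\in\mathcal P\}.$$

**Lemma 6.** *(a) A curve of action at most $C$ spends time at most $\varepsilon^{-2n-2}$ in $W$.*

*(b) The set $\mathcal N\cap\{|\psi|\le1/5\}$ is covered by $\varepsilon^{-2n-4}/\ell$ balls of radius $C\ell$.*

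**Proof.** (a) Take a maximal $1$-separated set of times at which the curve is in $W$. Divide $\mathbb T^n$ into cubes of side about $\varepsilon^2$. An arc between two of these times that lie in the same cube can be closed at cost $C\varepsilon^2$. By Definition 1, its excess is at least $\kappa\varepsilon/2$. So each cube accounts for at most $C/\varepsilon$ of the times.

(b) Fix $a,b\in\mathcal P$. Each point of $\mathcal N$ associated with this pair lies on a $d$-minimal curve from $a$ to $b$ made of two orbits. Start with one such curve. Suppose that an associated point $x$ with $|\psi(x)|\le1/5$ is, in $\mathbb T^n$, farther than $2\ell$ from all curves chosen so far. Then add a curve through $x$.

The new curve spends time at least $\ell/R$ within $\ell$ of $x$. So it gives mass at least $\ell/C$ to a bump of scale $\ell$ that is supported in $W$ and missed by the earlier curves. By (a), the chosen curves form a staircase. By (C1.ii), at most $1/\varepsilon$ curves are chosen.

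By (a) again, the part of each curve near $\{|\psi|\le1/5\}$ is covered by $C\varepsilon^{-2n-2}/\ell$ balls of radius $C\ell$. The number of pairs $(a,b)$ is bounded. ∎

Let $(\tau^\pm,I^\pm)$ be two clocks for $c$. The images of the balls of Lemma 6(b) under $(\tau^\pm\cdot\theta,\psi)$ have total area $O(\varepsilon)$. So there are $s^\pm\in I^\pm$ and $|\psi^\pm|<1/8$ such that $\mathcal N$ misses $\{\tau^\pm\cdot\theta=s^\pm,\ \psi=\psi^\pm\}$. Put
$$\Pi^0=\{\tau^-\cdot\theta=s^-,\ \psi^-\le\tilde\psi\le\psi^-+1\},\qquad \Pi^1=\{\tau^+\cdot\theta=s^+,\ \psi^++1\le\tilde\psi\le\psi^++2\}.$$

Next let $\tau$ be a fast clock. Double the radii of the balls and take them closed. By averaging, some level $\{\tau\cdot\theta=s\}$ meets at most $C\varepsilon^{-2n-4}$ of them. Intersect their union with this level, and let $\Gamma$ consist of the components that meet $\{|\psi|\le1/8\}$.

The diameters of these components add up to $O(\varepsilon)$. So $(c-c')\cdot d\theta$ has a primitive $\chi$ near $\Gamma$ with $|\chi|\le e^2$. By construction:

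- every point of $\mathcal N$ in $\Pi^0$, $\Pi^1$ or $\Gamma$ lies in the relative interior of that set;
- $\Gamma$ contains $\mathcal N\cap\{\tau\cdot\theta=s,\ |\psi|\le1/8\}$.

A minimizer from $a\in\mathcal P\cap O^0$ to $b\in\mathcal P\cap O^1$ meets $\Gamma$. Indeed, it lies in $\mathcal N$ and crosses $\{|\psi|\le1/8\}$ from side to side. By (1) and Lemma 1, $\int|\dot\gamma-\omega(c)|^2\le C\sqrt\varepsilon$ on each subarc of duration at most $\varepsilon^{-1/2}$. Since $|d\psi\cdot\omega(c)|\le C\sqrt\varepsilon$, the Cauchy–Schwarz inequality shows that the crossing lasts at least $\varepsilon^{-1/2}/C$. It also shows that $\tau\cdot\theta$ increases by more than $1$ during the crossing.

### 7.3. Steps

Let $n_0=\lceil\varepsilon^{-2n-3}\rceil$. A *step* is a concatenation of blocks $\gamma_0,\dots,\gamma_{2n_0+1}$ in $\mathbb T_k$ such that:

- it starts on a given level of $\tau^-$ and ends on a given level of $\tau^+$;
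- its first $n_0$ junctions lie in $\Pi^0$, the next one, $x_*$, lies in $\Gamma$, and the last $n_0$ lie in $\Pi^1$;
- the blocks before $x_*$ use the clock $\tau^-$, and those after $x_*$ use $\tau^+$.

Its *cost* is
$$\sum_{i\le n_0}S_c(\gamma_i)+\chi(x_*)+\sum_{i>n_0}S_{c'}(\gamma_i).$$
For each block, $\tau^\pm\cdot\Delta\gamma_i \bmod 1$ is confined to a closed set of measure $O(\varepsilon)$. We choose the threshold outside this set, so that it is never attained.

We will use the following criterion at each junction of a minimizer.

**(S)** *Suppose the junction lies in the relative interior of its prescribed subset of a level of some $\tau$, and $\tau\cdot\dot\gamma$ has the same strict sign on both sides. Then the two orbits join to form one orbit.*

To see this, take a short arc around the junction. Every nearby arc with the same ends crosses the level inside the prescribed set, so it yields an admissible competitor. The cost of this competitor differs from $\int(L+E)\,dt$ by a constant, because $d\chi=(c-c')\cdot d\theta$ where the class changes. So the arc is a local minimizer of this integral, and it solves the Euler–Lagrange equation.

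**Lemma 7.** *A step of least cost with given endpoints is a single orbit, of duration at most $C/e$.*

**Proof.** Let $x,y$ be the endpoints. For $a\in\mathcal P\cap O^0$ and $b\in\mathcal P\cap O^1$, build a competitor as follows.

1. Go from $x$ to $a$ along a minimizer.
2. Run $2n_0+2$ times around $\sigma_a$, marking $n_0$ points of $\Pi^0$ on alternate turns.
3. Go from $a$ to $b$ along a minimizer, marking a point of $\Gamma$.
4. Run $2n_0+2$ times around $\sigma_b$, marking $n_0$ points of $\Pi^1$ on alternate turns.
5. Go from $b$ to $y$ along a minimizer.

The marks can be placed so that each piece contains a full loop. This gives a step. Hence the least cost is at most
$$m_c(x,a)+m_c(a,b)+m_c(b,y)+Cn_0d^2 . \tag{4}$$
In particular, the minimizing step has bounded action, so its duration is at most $C/e$.

By Lemma 5, the middle third of $\gamma_i$ passes within $D$ of some $a_i\in\mathcal P$. Travelling from $O^1$ to $\Pi^0$ requires time at least $1/C$ in $W$. If $a_0,\dots,a_{n_0}$ all lay in $O^1$, the step would spend time at least $n_0/C$ in $W$. This contradicts Lemma 6(a). So $a_i\in O^0$ for some $i\le n_0$. Likewise $a_j\in O^1$ for some $j>n_0$.

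Let $\zeta_l$ be the arc of the step between its visits near $a_{l-1}$ and $a_l$. The cost is at least
$$m_c(x,a_0)+\sum_lS_c(\zeta_l)+m_c(a_{2n_0+1},y)-Cn_0d^2 .$$
Compare this with (4) for $a=a_i$ and $b=a_j$, and use the triangle inequality for $m_c$. For every $l$ we obtain
$$S_c(\zeta_l)\le m_c(a_{l-1},a_l)+Cn_0d^2 .$$
Since $Cn_0d^2\le d/2$, each $\zeta_l$ is $d$-minimal and each junction lies in $\mathcal N$. The junctions are therefore relative interior points, and (K2) gives the sign condition. Apply (S). ∎

### 7.4. Proof of Theorem 3

Choose a fast clock $\tau_i$ for each $c_i$. A *rest* at $c_i$ is a curve from $\{\tau_i\cdot\theta=0\}$ to itself with
$$\tau_i\cdot\Delta\gamma=\lfloor w_i\,\tau_i\cdot\omega(c_i)\rfloor .$$
Its cost is $S_{c_i}$. Join the rests at $c_i$ and $c_{i+1}$ as follows.

- If $|c_{i+1}-c_i|\le e^2$, use one step from $c_i$ to $c_{i+1}$, with clocks $\tau_i$ and $\tau_{i+1}$.
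- If $(c_i,c_{i+1})$ is a jump with data $\tau,J,\chi$, use two steps without change of class. The first is at $c_i$, with clocks $\tau_i$ and $\tau$. The second is at $c_{i+1}$, with clocks $\tau$ and $\tau_{i+1}$. They meet at a point $x\in J$, and we add $\chi(x)$ to the cost.

Consecutive pieces are joined in $\mathbb T^n$, and the lifts of the endpoints of each step are free. Fix the first and last points, and minimize the total cost. The constraints are closed and (2) bounds the durations, so a minimizer exists by Tonelli's theorem. Each step is an orbit, by Lemma 7.

Each rest is an orbit too. Cut it into arcs whose $\tau_i$-displacements lie between $\varepsilon^{-1/2}$ and $2\varepsilon^{-1/2}$. Each arc has action at most $C\sqrt\varepsilon$. This follows by comparison with a segment of velocity $\omega(c_i)+O(\sqrt\varepsilon)$ that has the same ends and the same $\tau_i$-displacement. By (1), such an arc of duration $T$ satisfies
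$$\int|\dot\gamma-\omega(c_i)|^2\le C(\sqrt\varepsilon+\varepsilon T).$$
Together with the value of the displacement, this forces $T\asymp\varepsilon^{-1/2}$. As in Lemma 1 we get $|p-c_i|\le C\sqrt\varepsilon$. So the rest lasts $(1+O(\sqrt\varepsilon))w_i$.

At the ends of a rest, both velocities are close to $\omega(c_i)$, so (S) applies.

At a junction in $J$, consider the two adjacent arcs of duration $1/\varepsilon$. They are $d$-minimal by Lemma 5. Replace them by any cheaper pair of curves joined in $J$, and insert a loop in the middle third of each adjacent block. This gives an admissible competitor, at an extra cost of at most $Cd^2$. So the hypothesis of (J) holds, and (S) applies again.

The minimizer is thus a single orbit. The remaining estimates follow from Lemmas 5 and 7. ∎

## 8. Resonances

We prove Theorem 4.

### 8.1. Slow systems

Let $p_0\in\Sigma$, and let $\Lambda$ be a primitive lattice of rank $\nu\in\{1,2\}$ orthogonal to $\omega(p_0)$. Let the rows of $K$ form a basis of $\Lambda$, so that $K:\mathbb T^n\to\mathbb T^\nu$ has connected fibers. We regard elements of $\Lambda$ also as covectors on $\mathbb T^\nu$.

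Put $Q=D^2h(p_0)$ and $A=KQK^T$. Let $Z(\varphi)$ be the average of $(P+V)(\cdot,p_0)$ over $K^{-1}\varphi$. The *slow system* is
$$\bar H(\varphi,\eta)=\tfrac12A\eta\cdot\eta+Z(\varphi).$$
Let $\bar\alpha$ be its $\alpha$-function. With $|v|^2=A^{-1}v\cdot v$, its action for the class $z$ is
$$\bar S_z(\varphi)=\int\big(\tfrac12|\varphi'|^2-Z(\varphi)-z\cdot\varphi'+\bar\alpha(z)\big)\,ds .$$

We use the following facts from weak KAM theory [16, 17, 21].

- The Peierls barrier $\bar m_z(x,y)$ is the lower limit, as $S\to\infty$, of the least action from $x$ to $y$ in time $S$. It is Lipschitz.
- The Aubry set is $\mathcal A(z)=\{x:\bar m_z(x,x)=0\}$. One has $\bar m_z(x,y)=\min_{a\in\mathcal A(z)}(\bar m_z(x,a)+\bar m_z(a,y))$.
- The relation $\bar m_z(x,y)+\bar m_z(y,x)=0$ divides $\mathcal A(z)$ into compact *static classes*. Each class supports a measure that minimizes the mean action among closed probability measures.
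- There is a $C^1$ *subsolution* $w$ such that $\rho=\bar\alpha(z)-\bar H(\varphi,z+\nabla w)$ is nonnegative and vanishes exactly on $\mathcal A(z)$. On each static class, $\bar m_z(x,y)=w(y)-w(x)$.
- The field $X=A(z+\nabla w)$ is Lipschitz on $\mathcal A(z)$. It generates there a flow made of solutions of the slow system.

**Lemma 8.** *Fix an admissible path. Almost surely, on each segment, with $\Lambda=\mathbb Zk$:*

**(G1)** *For every $p_0$ on the segment, $Z$ has finitely many maximum points.*

*Moreover, at each of the countably many points of rank two, with $\Lambda$ its full lattice:*

**(G2)** *For every $z$, each family of minimizing measures with disjoint supports in $\mathbb T^2$ is finite. In particular, there are finitely many static classes.*

**(G3)** *$Z$ has a single maximum point $O$.*

**(G4)** *For each $g\in\mathbb Z^2$, no two disjoint orbits homoclinic to $O$ both minimize $\int(\frac12|\varphi'|^2+\max Z-Z)$ among loops at $O$ of class $g$.*

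**Proof.** Lift measures from $\mathbb T^\nu$ to $\mathbb T^n$ using Haar measure on the fibers. Probability measures with disjoint supports form a staircase at every sufficiently small scale.

In (G1) we minimize $-Z$ over point masses. In (G2) we minimize the mean action over closed probability measures of bounded speed. These problems have the form of Lemma 3, with $\varepsilon=1$. They are Lipschitz in a parameter, $p_0$ or $z$, of dimension at most two. Restrict the parameter to a compact set and take a grid of mesh $\delta$. At a fixed scale, the probability of a staircase of size three among exact minimizers, for some parameter, is $O(\delta^{-2}\delta^3)$. It is therefore zero.

Now let $\xi$ be the coefficient of one bump, with fiber average $\bar V$, and fix the other coefficients. The function $\max Z$ is convex in $\xi$. It has a corner whenever $\bar V$ takes different values at two maximum points. This happens for countably many $\xi$, which proves (G3).

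For (G4), take a disc $U$ from a countable base and a bump with $\bar V=0$ on $U$. As long as $O\in U$, neither $O$ nor $\max Z$ depends on $\xi$. The least action is then an infimum of affine functions of $\xi$, with slopes proportional to $\int\bar V(\varphi)\,ds$. For suitable $U$ and $\bar V$, two disjoint minimizing homoclinic orbits give two different slopes. Again this happens for countably many $\xi$. ∎

### 8.2. Averaging

A *regime for $z$* is a sequence of pairs $(\varepsilon,c)$ such that
$$\varepsilon\to0,\qquad c\to p_0,\qquad \frac{K\omega(c)}{\sqrt\varepsilon}\to Az,\qquad \frac{|k\cdot\omega(c)|}{\sqrt\varepsilon}\to\infty\ \text{ for each }k\in\mathbb Z^n\setminus\Lambda .$$

**Lemma 9.** *Along a regime for $z$,*
$$\alpha(c)=h(c)+\varepsilon\big(\bar\alpha(z)-\tfrac12Az\cdot z+o(1)\big). \tag{5}$$
*If also $c\in\mathcal C$, then the following hold.*

*(a) There are $C^1$ functions $w_\varepsilon=\sqrt\varepsilon\,(w\circ K+o(1))$ such that, with $\rho$ and $X$ evaluated at $K\theta$,*
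$$L-c\cdot v+E-dw_\varepsilon\cdot v\ \ge\ C^{-1}|Kv-\sqrt\varepsilon X|^2+\varepsilon(\rho-o(1)).$$

*(b) Let $\varphi$ be a $C^1$ curve in $\mathbb T^\nu$ of duration $S\ge1$. Any two points above its ends are joined by a curve $\gamma$ with $K\gamma(t)=\varphi(\sqrt\varepsilon t)$ and*
$$S_c(\gamma)\le\sqrt\varepsilon\,\big(\bar S_z(\varphi)+C/S+o(1)\big).$$
*The error is uniform over $C^1$-compact families of curves. In particular, $m_c(x,y)\le\sqrt\varepsilon\,(\bar m_z(Kx,Ky)+o(1))$ uniformly on $\mathbb T^n$.*

**Proof.** Approximate $(P+V)(\cdot,p_0)$ uniformly by trigonometric polynomials. Let $f$ solve $\omega(c)\cdot\nabla f=-P_1$, where $P_1$ is the part of the approximating polynomial with harmonics outside $\Lambda$. If the approximation is improved slowly enough along the regime, then $\|f\|_{C^1}=o(\varepsilon^{-1/2})$.

Put $w_\varepsilon=\sqrt\varepsilon\,w\circ K+\varepsilon f$. Taylor's formula gives
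$$H(\theta,c+dw_\varepsilon)=h(c)+\varepsilon\big(\bar\alpha(z)-\rho-\tfrac12Az\cdot z+o(1)\big),$$
$$K\partial_pH(\theta,c+dw_\varepsilon)=\sqrt\varepsilon\,(X+o(1)).$$
The first formula gives the upper bound in (5).

Given $\varphi$, define $\gamma$ by
$$\dot\gamma=\omega(c)+\sqrt\varepsilon\,y,\qquad y=QK^TA^{-1}\big(\varphi'-K\omega(c)/\sqrt\varepsilon\big)+\zeta/S .$$
Here $\zeta\in\ker K$ is bounded and is chosen so that $\gamma$ has the required endpoint. The two terms of $y$ are orthogonal with respect to $Q^{-1}$, and
$$L-c\cdot\dot\gamma+h(c)=\varepsilon\big(\tfrac12Q^{-1}y\cdot y-(P+V)(\gamma,p_0)+o(1)\big).$$
In the slow time $s=\sqrt\varepsilon t$, the harmonics outside $\Lambda$ integrate to $o(1)$ by the Riemann–Lebesgue lemma. Hence
$$\int(L-c\cdot\dot\gamma+h(c))\,dt\le\sqrt\varepsilon\Big(\bar S_z(\varphi)+\big(\tfrac12Az\cdot z-\bar\alpha(z)\big)S+C/S+o(1)\Big).$$
Applying this to long closed curves of bounded slow action gives the lower bound in (5).

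For $c\in\mathcal C$ we have $E-\alpha(c)=o(\varepsilon)$. So (b) follows from the last inequality. Part (a) follows from the first two formulas, by Fenchel's inequality and the uniform convexity of $L$. ∎

**Lemma 10.** *Suppose $\mathcal A(z)$ has finitely many static classes. Let $Y\subset\mathbb T^\nu$ be compact, and take a regime for $z$ with $c\in\mathcal C$. Then $Y$ is disjoint from $\mathcal A(z)$ if and only if, for some $\kappa>0$ and eventually along the regime, every closed curve of duration $T\ge1$ that meets $K^{-1}Y$ has action at least $\kappa\min(\varepsilon T,\sqrt\varepsilon)$.*

**Proof.** If $Y$ meets $\mathcal A(z)$, Lemma 9(b) gives long closed curves through $K^{-1}Y$ of action $o(\sqrt\varepsilon)$.

Suppose instead that $Y$ is disjoint from $\mathcal A(z)$. Surround the static classes by neighborhoods $U_i'$ whose closures are disjoint from each other and from $Y$. Fix smaller neighborhoods $U_i''\Subset U_i'$. Outside $\bigcup U_i''$, the right side of Lemma 9(a) is at least $\sqrt\varepsilon\,|Kv|/C$. So it integrates to at least $\kappa_1\sqrt\varepsilon$ along any arc that crosses a shell $U_i'\setminus U_i''$, for some $\kappa_1>0$.

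Choose closed neighborhoods $U_i\subset U_i''$ of the classes so small that
$$\bar m_z(y,x)\le w(x)-w(y)+\kappa_1/4\qquad(x,y\in U_i).$$
Outside $U=\bigcup U_i$, the right side of Lemma 9(a) is eventually at least $\varepsilon/C$. This settles the case of a closed curve whose projection misses $U$.

Otherwise, cut the curve into *trips* and complementary arcs. A trip is a maximal arc whose projection lies outside $U$ and leaves $\bigcup U_i'$. There is at least one trip, and there are as many complementary arcs as trips. The action of a trip is at least its increment of $w_\varepsilon$ plus $\kappa_1\sqrt\varepsilon$.

A complementary arc, from $x$ to $y$, has both ends above the same $U_i$. Closed curves have nonnegative action, so by Lemma 9(b) the action of this arc is at least
$$-m_c(y,x)\ge w_\varepsilon(y)-w_\varepsilon(x)-\kappa_1\sqrt\varepsilon/2 .$$
The increments of $w_\varepsilon$ cancel in the sum, so the total action is at least $\kappa_1\sqrt\varepsilon/2$. ∎

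The two estimates of Lemma 9 also hold, trivially, for the slow system itself at classes $z'\to z$. So the same proof shows that $\mathcal A(z')$ misses $Y$ for all $z'$ near $z$.

### 8.3. The slow system at a double resonance

Let $\nu=2$. For a primitive $k\in\Lambda$, let $\mathcal U_k$ be the set of $z$ for which $\mathcal A(z)$ misses $\{|\bar\psi|\le1/4\}$ for some smooth $\bar\psi:\mathbb T^2\to\mathbb R/\mathbb Z$ of class $k$. This set is open, by the preceding remark. By Lemma 10, $\bar\psi\circ K$ is eventually a wall along any regime for $z$ with $c\in\mathcal C$.

**Lemma 11.** *A point $z$ belongs to $\mathcal U_k$ if and only if it is interior to the interval on which $\bar\alpha$ attains its minimum along $z+\mathbb Rk$.*

**Proof.** Let $z\in\mathcal U_k$. Take a closed form $\vartheta$ of class $k$ supported in $\{|\bar\psi|\le1/4\}$, where $\rho>0$. For small $\delta$ we have $\bar H(\varphi,z+\nabla w\pm\delta\vartheta)\le\bar\alpha(z)$. Hence $\bar\alpha(z\pm\delta k)\le\bar\alpha(z)$, and convexity gives the claim.

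Conversely, suppose $\bar\alpha(z\pm\delta k)=\bar\alpha(z)$, with subsolutions $w_\pm$. Put
$$\psi_0=k\cdot\varphi+\frac{w_+-w_-}{2\delta}.$$
Along any curve, $\bar S_z$ minus the increment of $(w_++w_-)/2$ is at least $\delta$ times the absolute increment of $\psi_0$. So $\psi_0$ is constant modulo $1$ on each static class. By (G2), $\psi_0(\mathcal A(z))$ is finite. Smoothing $\psi_0$ and reparametrizing the circle gives $\bar\psi$. ∎

For $F\ge0$, measure lengths with the element $\sqrt{2(F+\max Z-Z)}\,|d\varphi|$. By the Maupertuis principle,
$$B_F:=\{\bar\alpha\le\max Z+F\}=\{z:\ z\cdot[\varphi]\le\operatorname{length}(\varphi)\text{ for all closed }\varphi\}.$$
This is a symmetric convex body. By (G3), its interior contains $0$ even when $F=0$.

For a primitive $g\in\mathbb Z^2$, let $|g|_F$ be the least length of a closed curve of class $g$. It is continuous, strictly increasing and unbounded in $F$. Hedlund's lemma (see [2]) states that
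$$\max_{z\in B_F}z\cdot g=|g|_F .$$
It holds for any continuous nonnegative conformal factor, because a generic closed curve of class $jg$, lifted to $\mathbb R^2/\mathbb Zg$, splits into simple loops of which at least $j$ have class $g$. We call the set where the maximum is attained the *face* of $g$.

If $z$ lies in this face, every shortest closed curve of class $g$ has length $\oint(z+\nabla w)\cdot d\varphi$. So it lies in $\mathcal A(z)$ and follows the flow of $X$. The only possible zero of $X$ on $\mathcal A(z)$ is $O$, when $F=0$. Hence such a curve is a periodic orbit or a finite chain of orbits homoclinic to $O$.

We call $g$ *simple* at level $F$ if no shortest curve is a chain of two or more orbits. For $F>0$, every primitive class is simple.

**Lemma 12.** *If $g$ is simple at level $F$, its face has positive length.*

**Proof.** By (G2) and (G4), the shortest curves are finitely many disjoint Jordan curves. So they miss a closed annulus of class $g$ that does not contain $O$. Let $\vartheta$ be a closed form supported in this annulus, whose class $k$ is primitive with $k\cdot g=0$.

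Subtract $\delta|\vartheta|$ from the conformal factor. Curves of class $g$ that meet the annulus exceed $|g|_F$ in length by a fixed amount. So for small $\delta$ the least length is unchanged. Take $z$ in the face of $g$ for the new metric. Then $z\pm\delta k$ both lie in the face of $g$ in $B_F$. ∎

Let $k\cdot g=0$. The lines parallel to $k$ are the lines $z\cdot g=b$. If $|b|<|g|_0$, the minimum of $\bar\alpha$ on such a line is attained along a chord of $B_0$. If $|b|=|g|_F$, it is attained along the face of $\pm g$ in $B_F$. The set $\mathcal U_k$ is open and meets each line in an interval. Lemmas 11 and 12 therefore give the following.

- If $g$ is simple at level $0$, then $\mathcal U_k$ is connected and contains $0$.
- Otherwise, each point of $\mathcal U_k$ is joined within $\mathcal U_k$ either to $0$, or to points outside $B_0$ that converge to a point $z_0$ in the face of $\pm g$ in $B_0$.

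**Lemma 13.** *Suppose $g$ is not simple at level $0$, and let $z_0$ lie in its face. Then $\mathcal A(z_0)$ is a single static class, made of $O$ and finitely many homoclinic orbits whose classes generate $\mathbb Z^2$. Moreover, $z_0$ lies in the face of a class $g'$ that is simple at level $0$.*

**Proof.** Each homoclinic orbit in $\mathcal A(z_0)$ closes up to a Jordan curve, whose class $g_i$ is primitive and satisfies $z_0\cdot g_i>0$. Some shortest curve of class $g$ is a chain of at least two such orbits. Since $g$ is primitive, two of them have independent classes. They meet only at $O$. So their classes form a basis of $\mathbb Z^2$, and their lifts divide the plane into bounded tiles.

Any other orbit in $\mathcal A(z_0)$ stays in one tile. Its length, which is the integral of $(z_0+\nabla w)\cdot d\varphi$, is therefore finite. This length equals $\int2(\max Z-Z)\,ds$, so the orbit tends to $O$ in both time directions. It joins two vertices of the tile and minimizes the action in its class. By (G4), there are finitely many such orbits.

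All the classes $g_i$ lie in the half-plane $z_0\cdot g>0$. Let $g'$ be one with an extreme direction. Then $z_0$ lies in the face of $g'$. A shortest chain of class $g'$ consists of orbits in $\mathcal A(z_0)$ whose classes add up to $g'$. By extremality it has only one link. ∎

Let $k'\cdot g'=0$, with $k'$ primitive. Interior points of the face of $g'$ belong to the open set $\mathcal U_{k'}$ and accumulate at $z_0$. Consequently, in the second alternative above, we can find $z\in\mathcal U_k$ and $z'\in\mathcal U_{k'}$, arbitrarily close to $z_0$, with
$$\bar\alpha(z)=\bar\alpha(z')>\max Z . \tag{6}$$
Here $z$ is joined within $\mathcal U_k$ to the given point, and $z'$ is joined within $\mathcal U_{k'}$ to $0$.

### 8.4. Jumps

**Lemma 14.** *Let $z_0$ be as in Lemma 13. Let $z\in\mathcal U_k$ and $z'\in\mathcal U_{k'}$ be sufficiently close to $z_0$ and satisfy (6). Given a regime $(\varepsilon,c)$ for $z$ with $c\in\mathcal C$, there is a regime $(\varepsilon,c')$ for $z'$ with $c'\in\mathcal C$ such that, for some $\kappa>0$, both $(c,c')$ and $(c',c)$ are eventually jumps.*

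**Proof.** By (5), for fixed $\zeta\in\mathbb R^2$,
$$\alpha(c+\sqrt\varepsilon K^T\zeta)-\alpha(c)=\varepsilon\big(\bar\alpha(z+\zeta)-\bar\alpha(z)+o(1)\big). \tag{7}$$
The function $\bar\alpha(tz')$ is strictly increasing near $t=1$. So there is $t=1+o(1)$ for which $c'=c+\sqrt\varepsilon K^T(tz'-z)$ lies in $\mathcal C$.

*The clock.* Choose a primitive $\tau\in\Lambda$ whose direction is close to that of $z_0$. The ray from $z$ in the direction $-\tau$ then meets $B_0$, and so does the ray from $z'$. Convexity and (7) give (K1) for $c$ and $c'$, with $\kappa$ small.

The critical values of $\tau\cdot\varphi$ along the homoclinic orbits of $\mathcal A(z_0)$, together with $\tau\cdot O$, form a closed set of measure zero. Choose a closed arc $I$ disjoint from this set. Then $\tau\cdot X\ne0$ on $\mathcal A(z_0)\cap\{\tau\cdot\varphi\in I\}$, where $X$ is the field for $z_0$.

Fix $s\in I$. Remove from the circle $\{\tau\cdot\varphi=s\}$ an open arc whose closure misses $\mathcal A(z_0)$. Let $J$ be the preimage under $K$ of what remains. Since $c-c'$ lies in the span of $\Lambda$, it has a primitive $\chi=O(|c-c'|)$ near $J$.

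*Conditions (K2) and (J).* Suppose one of these fails for arbitrarily small $\varepsilon$, for pairs $z,z'$ arbitrarily close to $z_0$. Then it fails along a sequence in which $(\varepsilon,c)$ and $(\varepsilon,c')$ are both regimes for $z_0$. In particular $|c-c'|=o(\sqrt\varepsilon)$.

Let $\gamma$ be the offending broken curve, with its junction at time $0$. Put $\varphi_\varepsilon(s)=K\gamma(s/\sqrt\varepsilon)$. By Lemma 1 and the bound $|\dot p|\le C\varepsilon$, a subsequence converges, locally in $C^1$ on each half-line, to a curve $\varphi$. We claim that for all $s_-<0<s_+$,
$$\int_{s_-}^{s_+}\big(C^{-1}|\varphi'-X(\varphi)|^2+\rho(\varphi)\big)ds\ \le\ \bar m_{z_0}\big(\varphi(s_-),\varphi(s_+)\big)-w(\varphi(s_+))+w(\varphi(s_-)). \tag{8}$$

To prove this, bound the action of $\gamma$ from below by Lemma 9(a). Bound it from above by comparison with the curves of Lemma 9(b). These comparison curves can be made admissible, as follows. Almost optimal slow curves for $\bar m_{z_0}$ may be taken through $O$. At arbitrarily small cost we may insert loops that follow the homoclinic orbits.

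- For (K2), this lets us reach either lift of the endpoint in the double cover, because the homoclinic classes generate $\mathbb Z^2$.
- For (J), it lets us cross $\{\tau\cdot\varphi=s\}$ near $\mathcal A(z_0)$, hence at a point of $J$. On curves of bounded slow length, the functional in (J) differs from $S_c$ by $o(\sqrt\varepsilon)$.

This proves (8). Its right side is bounded, so $\rho(\varphi)$ is integrable. We may therefore let $s_\pm\to\pm\infty$ in such a way that $\varphi(s_\pm)$ approaches $\mathcal A(z_0)$. Since there is only one static class, the right side of (8) then tends to $0$.

Hence $\varphi(0)\in\mathcal A(z_0)$ and $\varphi'(0^\pm)=X(\varphi(0))$. So eventually both one-sided values of $\tau\cdot\dot\gamma$ have the sign of $\tau\cdot X(\varphi(0))\neq0$. In the case of (J), the junction is also interior to $J$. This is a contradiction. The argument is symmetric in $c$ and $c'$. ∎

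### 8.5. Proof of Theorem 4

Assume the conclusions of Lemma 8.

*Away from finitely many double resonances.* Consider a segment in $k^\perp$, and list its points of rank two as $q_1,q_2,\dots$. For $k'\notin\mathbb Zk$, the function $k'\cdot\omega$ has at most one zero on the segment. This zero is simple and is one of the $q_i$.

We claim that, for some $j$ and all $\varepsilon<1/j$, the class $c(p)$ has a wall with $\kappa=1/j$ whenever $p$ is at distance at least $j\sqrt\varepsilon$ from $q_1,\dots,q_j$. Moreover, the wall can be taken to be a function of $k\cdot\theta$.

Otherwise, choose a counterexample for each $j$ and pass to a convergent subsequence. This is a regime for $z=0$, with $\Lambda=\mathbb Zk$. The Aubry set $\mathcal A(0)$ is the set of maximum points of $Z$, which is finite by (G1). So Lemma 10 gives walls, a contradiction.

Thus there are a finite set $\mathcal Q$ of points of rank two and a constant $M_0$ with the following property. For small $\varepsilon$, walls exist with a uniform $\kappa$ at all points of the path at distance at least $M_0\sqrt\varepsilon$ from $\mathcal Q$. We include in $\mathcal Q$ all vertices of rank two.

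*Near a point $p_0\in\mathcal Q$.* Let $\Lambda$ be the lattice of $p_0$. For $p\in\Sigma$ within $C\sqrt\varepsilon$ of $p_0$, put
$$z(p)=A^{-1}K\omega(p)/\sqrt\varepsilon .$$
Whenever $z(p)\to z$, the pairs $(\varepsilon,c(p))$ form a regime for $z$.

In the tangential coordinate $(p-p_0)/\sqrt\varepsilon$, the map $z(\cdot)$ is $o(1)$-close to a linear surjection onto $\mathbb R^2$. So any polygonal path in the $z$-plane can be followed, up to $o(1)$, by a path in $\Sigma$ of length $O(\sqrt\varepsilon)$, with prescribed endpoints above its ends. If the polygonal path lies in $\mathcal U_k$, then Lemma 10 and compactness give walls along it with a uniform $\kappa$.

Let $p_-$ be the point where our path enters the $M_0\sqrt\varepsilon$-neighborhood of $p_0$, along a segment in $k^\perp$. Then $z(p_-)$ converges to some $z_-$. Along a subsequence, the walls already found at $c(p_-)$ contain a fixed slab $\{k\cdot\theta\in I'\}$. Lemma 10, now with $\nu=2$, shows that $\mathcal A(z_-)$ misses this slab. So $z_-\in\mathcal U_k$.

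By Section 8.3, one of two things happens. Either $z_-$ is joined to $0$ within $\mathcal U_k$. Or it is joined to $0$ by a path in $\mathcal U_k$, a pair $z,z'$ as in Lemma 14, and a path in $\mathcal U_{k'}$. Accordingly, $c(p_-)$ is joined to $c(p_0)$ by paths of classes with walls and at most one jump. The same construction, in reverse, joins $c(p_0)$ to the class at the exit point.

We have obtained finitely many jumps and finitely many paths in $\mathcal C$ of bounded length. All of them lie within $C\sqrt\varepsilon$ of the admissible path and share one value of $\kappa$. Subdividing the paths at mesh $e^2$ gives the required sequence. ∎
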